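\documentclass{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\def\BK{\mathbb K}
\def\BC{\mathbb C}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\Sk{\mathrm{Sk}}
\def\SL{\mathrm{SL}}
\def\Inv{\mathrm{Inv}}
\def\vol{\mathrm{vol}}

\begin{document}

\title{The growth of skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\em Key words and phrases: skein modules, Witten's finiteness
conjecture, triangulations, Dehn filling, hyperbolic volume}}


\begin{abstract}
We prove, for every semisimple group, that the dimension of the skein module
of a closed $3$-manifold is at most exponential in the number of tetrahedra,
and that exponential growth occurs. We also find the maximal rate of growth
under Dehn filling, and deduce a bound in terms of hyperbolic volume and
short geodesics.
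\end{abstract}

\maketitle

\section{Introduction}

\subsection{Witten's finiteness conjecture}

In this paper we determine how fast the dimension of a skein module can grow
with the complexity of a closed $3$-manifold. Witten conjectured that this
dimension is finite. We show that its largest value, among manifolds made of
$t$ tetrahedra, lies between two exponential functions of $t$. This holds for
every semisimple group and every quantum parameter that is not a root of
unity.

We begin with what is known. Gunningham, Jordan and Safronov \cite{GJS} proved
finiteness for all reductive groups, after completion at $q=1$; see \cite{Ba}
for a derived version. For the Kauffman bracket skein module (the case of
$\SL_2$) at generic $q$, finiteness without completion was proved by
Belletti--Detcherry \cite{BD} and by Jordan--Romaidis \cite{JR}. Dimensions of
Kauffman bracket skein modules were computed for lens spaces in \cite{HP} and
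studied for Dehn fillings in \cite{DKS,K}, and lower bounds are given in
\cite{D}.

The closest work to ours is that of Belletti \cite{B}, who bounds the dimension
of the Kauffman bracket skein module in terms of a Heegaard splitting. We have
not compared our estimates for $\SL_2$ with those that may be extracted from
\cite{B}. In higher rank we know of no earlier upper bound. Our proof uses none
of the finiteness theorems above.

\subsection{Skein modules, triangulations and slopes}

Let $G \neq 1$ be a connected complex semisimple group of rank $r$. Fix a field
$\BK$ of characteristic zero and an element $q \in \BK^\times$ which is not a
root of unity, together with a root of $q$ sufficient to define the $R$-matrix.
Consider the ribbon category of finite dimensional representations of the
quantum group whose weights lie in the character lattice $P$ of a maximal torus
of $G$.

The {\em skein module} $\Sk_G(M)$ of an oriented $3$-manifold $M$ is the
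$\BK$-vector space spanned by isotopy classes of ribbon graphs in $M$, colored
by this category, modulo the relations that hold in a ball under the
Reshetikhin--Turaev functor; see \cite{GJS,Tu}. For $G=\SL_2$ it is isomorphic
to the Kauffman bracket skein module.

By a {\em triangulation} we mean a connected complex obtained from $t$ oriented
tetrahedra by gluing their faces in pairs, reversing orientation, so that the
link of each vertex is a sphere or a torus. Removing small neighborhoods of the
vertices of the second kind leaves a compact $3$-manifold $X$, whose boundary
consists of $s \geq 0$ triangulated tori. A {\em slope} $\mu$ is an isotopy
class of essential simple closed curves on one of these tori. Its {\em length}
$\|\mu\|$ is the least number of times that a representative, disjoint from the
vertices, crosses the edges. Given one slope on each torus,
$X(\mu_1,\dots,\mu_s)$ denotes the closed manifold obtained by Dehn filling.

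\subsection{Three bounds for the dimension}

In the following statements, the constants do not depend on $\BK$ or $q$.

\begin{theorem}
\label{thm.1}
{\bf (Exponential growth)}
There are constants $C_G>c_G>1$ with the following properties.
\newline
{\rm (a)} If a closed oriented $3$-manifold $M$ has a triangulation with $t$
tetrahedra, then
$$
\dim \Sk_G(M) \leq C_G^{\,t}.
$$
For $G=\SL_2$ one may take $C_G=36^3$.
\newline
{\rm (b)} For all large $t$, some closed oriented $M$ with at most $t$
tetrahedra satisfies $\dim \Sk_G(M) \geq c_G^{\,t}$.
\end{theorem}

Part (a) is the case $s=0$ of the next theorem, in which no slope is excluded.

\begin{theorem}
\label{thm.2}
If $X$ has a triangulation with $t$ tetrahedra, then for all slopes
$\mu_1,\dots,\mu_s$ we have
\begin{equation}
\label{eq.main}
\dim \Sk_G(X(\mu_1,\dots,\mu_s)) \leq C_G^{\,t} \prod_{i=1}^s
\bigl(5\|\mu_i\|\bigr)^{r}.
\end{equation}
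The exponent $r$ cannot be lowered, whatever the constants.
\end{theorem}

For hyperbolic manifolds, the right hand side can be bounded geometrically.

\begin{theorem}
\label{thm.3}
There are a universal constant $\epsilon>0$ and a constant $C'_G$ such that
every closed oriented hyperbolic $3$-manifold $M$ satisfies
$$
\dim \Sk_G(M) \leq (C'_G)^{\vol(M)} \prod_{\gamma} \ell(\gamma)^{-r/2},
$$
where $\gamma$ runs over the unoriented primitive closed geodesics of length
$\ell(\gamma)<\epsilon$.
\end{theorem}

\section{Proof}

The upper bound comes from comparing two rates of growth. A triangulation
splits $M$ into handlebodies $W$ and $H$. Using $H$, we turn each member of a
linearly independent family in $\Sk_G(M)$ into many independent skeins in $W$,
and then we count how many skeins $W$ can hold.

This mechanism is modeled on Joseph's proof of Bernstein's inequality for the
Weyl algebra; see \cite[Ch.~9]{Co}. Polynomial growth of skeins with respect to
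a system of discs is also a main ingredient of \cite{BD}. The color $\omega_k$
below is a substitute for the Kirby color and its killing property \cite{Li}.
To obtain a bound which is exponential in $t$, we arrange that all
constructions have bounded cost in each tetrahedron.

\subsection{Some lemmas on representations}

Let $\Phi$ be the root system of $G$, $N$ the number of positive roots, $\rho$
half their sum, and
$$
d=\dim G=r+2N.
$$
Short roots satisfy $(\alpha,\alpha)=2$. The {\em size} of a weight is
$|\lambda|=\max_{\alpha \in \Phi}\langle \alpha^\vee,\lambda\rangle$. This is a
norm, invariant under the Weyl group. The size of a representation is the
largest size of one of its weights. It is subadditive under tensor product, and
the irreducible representation $V_\lambda$ has size $|\lambda|$. We write
$\Inv(V)$ for the space of invariants of $V$.

We will use the following standard facts \cite{Ja,BK}. Since $q$ is not a root
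of unity, our category is semisimple, with the same weight multiplicities and
tensor product multiplicities as for $G$. The twist of $V_\lambda$ is
$q^{(\lambda,\lambda+2\rho)}$, and its quantum dimension is
\begin{equation}
\label{eq.qdim}
\dim_q V_\lambda=\prod_{\alpha>0}
\frac{q^{(\alpha,\lambda+\rho)}-q^{-(\alpha,\lambda+\rho)}}
{q^{(\alpha,\rho)}-q^{-(\alpha,\rho)}} \neq 0.
\end{equation}
A Weyl invariant element $\omega=\sum_\xi a_\xi e^\xi$ of $\BK[P]$ is a linear
combination of irreducible characters, whose highest weights lie in the convex
hull of its exponents. Thus it may be used to color a circle. A $0$-framed,
suitably oriented circle of color $\omega$ around a strand of color $V_\nu$ can
be erased, at the cost of the factor
\begin{equation}
\label{eq.encircle}
\omega(\nu):=\sum_\xi a_\xi\, q^{2(\xi,\nu+\rho)}.
\end{equation}

\begin{lemma}
\label{lem.upper}
There is a constant $a \geq 1$, equal to $1$ for $\SL_2$, with the following
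properties.
\newline
{\rm (a)} There are at most $a(n+1)^r$ dominant weights $\lambda$ of size at
most $n$, and for each of them $\dim V_\lambda \leq a(n+1)^N$.
\newline
{\rm (b)} If $m \geq 3$ and $V_1,\dots,V_m$ are irreducible, of sizes at most
$n_1,\dots,n_m$, then
$$
\dim \Inv(V_1 \otimes \dots \otimes V_m) \leq
a(n_3+1)^{N-r}\prod_{i=4}^m a(n_i+1)^N .
$$
\end{lemma}

\begin{proof}
Part (a) follows from counting lattice points and from Weyl's dimension
formula.

The multiplicity of a weight $\xi$ in $V_\lambda$ is at most the number of ways
to write $\lambda-\xi$ as a sum of positive roots. Such an expression is
determined by the coefficients of the $N-r$ nonsimple roots, and these are
$O(|\lambda|)$. So, after enlarging $a$, the weight spaces of $V_3$ have
dimension at most $a(n_3+1)^{N-r}$. The right hand side of (b) then bounds the
dimension of every weight space of $V=V_3\otimes\dots\otimes V_m$. Finally, the
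multiplicity of $V_\lambda$ in $V_\nu\otimes V$ is at most the multiplicity of
the weight $\lambda-\nu$ in $V$; see \cite{PRV}. Apply this with
$V_\lambda=V_1^*$ and $V_\nu=V_2$.
\end{proof}

\begin{lemma}
\label{lem.colors}
There are constants $b,\beta>0$ such that, for every integer $k \geq 1$, one
can find a set $\Lambda_k$ of dominant weights and a Weyl invariant element
$\omega_k\in\BK[P]$ with the following properties.
\newline
{\rm (a)} $\Lambda_k$ is closed under duality and has at least $k^r$ elements,
all of size at most $bk$.
\newline
{\rm (b)} For all $\lambda_1,\dots,\lambda_4\in\Lambda_k$ we have
$\dim\Inv(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_4})\geq\beta k^{2N-r}$.
\newline
{\rm (c)} $\omega_k$ is a combination of representations of size at most $bk$.
It satisfies $\omega_k(0)=1$, and $\omega_k(\nu)=0$ whenever $\nu\neq0$ and
$V_\nu\subset V_\lambda\otimes V_{\lambda'}$ with
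$\lambda,\lambda'\in\Lambda_k$.
\newline
For $\SL_2$ one may take $b=4$ and $\beta=1$.
\end{lemma}

\begin{proof}
Let $I(\lambda_1,\dots,\lambda_4)$ denote the dimension in (b). We may compute
it for the classical group. If $U$ is a maximal unipotent subgroup of $G$,
these numbers are the dimensions of the graded pieces of the ring
$(\BC[G/U]^{\otimes4})^G$, which is an integral domain. Hence, for quadruples
$\boldsymbol\lambda$ and $\boldsymbol\nu$ of dominant weights,
\begin{equation}
\label{eq.monotone}
I(\boldsymbol\nu)\geq1 \quad\Longrightarrow\quad
I(\boldsymbol\lambda+\boldsymbol\nu)\geq I(\boldsymbol\lambda).
\end{equation}

Let $\eta_1,\dots,\eta_r$ be the fundamental weights, all multiplied by one
positive integer so that they lie in the root lattice. Each $V_{\eta_j}$ has a
nonzero weight space of weight $0$. So for $\sigma=2m\rho$ with $m$ large,
which we now fix, we have $V_\sigma\subset V_{\eta_j}\otimes V_\sigma$ for all
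$j$. We also have $V_{\sigma+\eta_j}\subset V_{\eta_j}\otimes V_\sigma$. Since
$V_\sigma$ is self-dual, these inclusions give
$V_{\eta_j}^*\subset V_\sigma\otimes V_\sigma$ and
$V_{\eta_j}\subset V_{\sigma+\eta_j}\otimes V_\sigma$. Therefore $I\geq1$ on
the quadruples
\begin{equation}
\label{eq.basic}
(\sigma,\sigma,\sigma,\sigma), \qquad (\sigma+\eta_j,\sigma,\sigma,\sigma)
\end{equation}
and on their permutations. Define
$$
\Lambda_k=\Bigl\{(4r+1)k\sigma+\sum_{j=1}^r n_j\eta_j \ : \ 0\leq n_j<k
\Bigr\}.
$$
This set satisfies (a) if $b$ is large. A quadruple of its elements is the sum
of $(k\sigma,k\sigma,k\sigma,k\sigma)$ and of $4rk$ permutations of the
quadruples \eqref{eq.basic}. By \eqref{eq.monotone}, it suffices to prove the
estimate in (b) when all four weights equal $k\sigma$. Write
$V_{k\sigma}\otimes V_{k\sigma}=\bigoplus_\nu V_\nu^{\oplus m_\nu}$. The
Cauchy--Schwarz inequality and Lemma \ref{lem.upper}(a) give
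$$
I(k\sigma,k\sigma,k\sigma,k\sigma)=\sum_\nu m_\nu^2
\geq\frac{(\dim V_{k\sigma})^4}{\sum_{|\nu|\leq2k|\sigma|}(\dim V_\nu)^2}
\geq\frac{(2mk+1)^{4N}}{a^3(2k|\sigma|+1)^{2N+r}} .
$$
This proves (b).

For (c), let $n=2\max_{\lambda\in\Lambda_k}|\lambda|$, let $h_\alpha$ be the
Coxeter number of the component of $\Phi$ containing $\alpha$, and put
$$
\omega=\prod_{\alpha\in\Phi}\prod_{j=1}^{n}
\Bigl(e^\alpha-q^{(\alpha,\alpha)(h_\alpha-1+j)}\Bigr).
$$
This element is Weyl invariant and its exponents have size $O(k)$. Since $q$ is
not a root of unity, $\omega(\nu)=0$ if and only if
$\langle\alpha^\vee,\nu+\rho\rangle=h_\alpha-1+j$ for some $\alpha$ and some
$1 \leq j \leq n$. This does not happen for $\nu=0$, because
$\langle\alpha^\vee,\rho\rangle\leq h_\alpha-1$. It does happen for every
dominant $\nu$ with $0<|\nu|\leq n$: take for $\alpha^\vee$ the highest coroot
of a component on which $\nu$ is nonzero, and
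$j=\langle\alpha^\vee,\nu\rangle$. So $\omega_k=\omega/\omega(0)$ satisfies
(c), if $b$ is large.

For $\SL_2$, identify weights with integers and use instead
$\Lambda_k=\{2k,2k+2,\dots,4k\}$. The tensor product of two representations
from this set contains every representation from it, which gives (b) with
$\beta=1$. The constituents of such a product have even highest weights, at
most $8k$. With $\zeta_j=q^{2j+1}+q^{-2j-1}$, we may therefore take
$$
\omega_k=\prod_{j=1}^{4k}\frac{e^{1}+e^{-1}-\zeta_j}{\zeta_0-\zeta_j}.
$$
The denominators are nonzero, since
$\zeta_j-\zeta_0=(q^j-q^{-j})(q^{j+1}-q^{-j-1})$.
\end{proof}

\subsection{Some lemmas on handlebodies}

Fix a triangulation of $X$ with $t$ tetrahedra, $2t$ faces, $E$ edges, $v$
spherical vertices and $s$ toral vertices. The Euler characteristic of the
complex is $s$, so
\begin{equation}
\label{eq.euler}
E=t+v.
\end{equation}
Let $M=X(\mu_1,\dots,\mu_s)$. Think of $M$ as the union of $t$ truncated
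tetrahedra, a ball at each spherical vertex, and a solid torus at each toral
vertex. Let $W$ be the union of these balls and solid tori with thin tubes
around the edges. The closure $H$ of $M-W$ is a regular neighborhood of the
dual graph of the triangulation. Put $\Sigma=\partial W=\partial H$.

Each face $f$ meets $H$ in a disc, whose boundary we denote by $m_f$. In $W$ we
choose the following disjoint discs.
\begin{itemize}
\item For each edge $e$, a cross-section $D_e$ of its tube.
\item For $1\leq i\leq s$, a meridian disc $D_i$ of the $i$th solid torus,
whose boundary misses the tubes and crosses the edges of the vertex link
$\|\mu_i\|$ times.
\end{itemize}
We write $D_j$ for a disc of either kind. These $E+s$ discs cut $W$ into $v+s$
balls. The copies of the discs in the boundary of a ball are its {\em sides}.
Every ball has at least three sides. Indeed, a triangulated sphere has at least
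three vertices, and the ball at the $i$th toral vertex has two copies of $D_i$
and at least one other side.

\begin{lemma}
\label{lem.graph}
There is a copy $\Gamma\subset\Sigma$ of the dual graph, with one $4$-valent
vertex in each tetrahedron, which crosses each $m_f$ exactly once, and such
that the numbers
$$
c_j=\#\Bigl(\partial D_j\cap\bigl(\Gamma\cup{\textstyle\bigcup_f} m_f\bigr)
\Bigr)
$$
satisfy
$$
c_e\geq1,\qquad \sum_e c_e\leq9t,\qquad 1\leq c_i\leq5\|\mu_i\|.
$$
\end{lemma}

\begin{proof}
The part of $\Sigma$ in a tetrahedron consists of four hexagons, one at each
vertex, and six rectangles, one along each edge. The curves $\partial D_e$
cross each rectangle in one arc. The curve $\partial D_i$ crosses the hexagons
in $\|\mu_i\|$ arcs altogether. The union of the curves $m_f$ meets each
$\partial D_e$, in a total of $6t$ points, and it meets $\partial D_i$ in
$\|\mu_i\|$ points.

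On each $m_f$ choose a point $p_f$ which lies on a side of a hexagon and on
none of the discs. In a given tetrahedron, choose a hexagon which contains one
of the four points $p_f$, and a generic point $o$ inside it. This hexagon, the
three adjacent rectangles and the three other hexagons form a disc, with the
four points $p_f$ on its boundary. Draw it as a round disc in which the arcs of
the curves $\partial D_j$ are disjoint chords, and join $o$ to the four points
by straight segments. Let $\Gamma$ be the union of these segments over all
tetrahedra.

Each segment crosses each chord at most once. One of the four segments misses
the three chords that come from the discs $D_e$, and each of the others meets
at most one of them. So $\Gamma$ meets the curves $\partial D_e$ in at most
$3t$ points, and $\partial D_i$ in at most $4\|\mu_i\|$ points.
\end{proof}

A skein in $W$, or in a collar of $\Sigma$, has {\em width at most} $(n_j)$ if
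it is a linear combination of ribbon graphs which cross each $D_j$
transversally, along strands whose colors have total size at most $n_j$. (In a
collar, $D_j$ is understood as the annulus over $\partial D_j$.) Let $\F(n_j)$
be the subspace of $\Sk_G(W)$ formed by the skeins of width at most $(n_j)$.

\begin{lemma}
\label{lem.count}
{\rm (Counting skeins in $W$)}
For fixed $n_0$ and $n\to\infty$,
$$
\dim\F(c_jn+n_0)\leq(1+o(1))\,a^{7t}(9n)^{td}\prod_{i=1}^s(5\|\mu_i\|)^r .
$$
\end{lemma}

\begin{proof}
Put $n_j=c_jn+n_0$. Decompose the tensor product of the strands through each
$D_j$ into irreducible representations. Then a single strand crosses $D_j$, at
a fixed point, with a color $\nu_j$ of size at most $n_j$. The content of each
ball evaluates to an invariant tensor. Hence
$$
\dim\F(n_j)\leq\sum_{(\nu_j)}\ \prod_{\text{balls }B}
\dim\Inv\Bigl(\bigotimes_{\text{sides of }B}V_{\nu_j}^{\pm}\Bigr),
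$$
where the two sides of $D_j$ carry $V_{\nu_j}$ and its dual. Apply Lemma
\ref{lem.upper}. In the ball at the $i$th toral vertex, list the two copies of
$D_i$ first. We obtain
\begin{equation}
\label{eq.count}
\dim\F(n_j)\leq a^{3(E+s)-2(v+s)}\prod_j(n_j+1)^{\varepsilon_j}.
\end{equation}
Here $\varepsilon_j$ is $r$ plus a contribution from each of the two sides of
$D_j$. The first two sides of a ball contribute $0$, the third contributes
$N-r$, and the others contribute $N$. By \eqref{eq.euler},
$$
\varepsilon_i=r,\qquad \varepsilon_e\leq d,\qquad
\sum_j\varepsilon_j=(E+s)d-(v+s)d=td,\qquad
\sum_e(d-\varepsilon_e)=vd+sr.
$$
The exponent of $a$ in \eqref{eq.count} is $3t+v+s\leq7t$. By Lemma
\ref{lem.graph},
$$
sr+\sum_e\varepsilon_ec_e
=sr+d\sum_ec_e-\sum_e(d-\varepsilon_e)c_e\leq9td.
$$
Apply the inequality of arithmetic and geometric means to the numbers $c_e$,
with weights $\varepsilon_e$, and the number $1$, with weight $sr$. The weights
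add up to $td$, so $\prod_ec_e^{\varepsilon_e}\leq9^{td}$. Together with
$c_i\leq5\|\mu_i\|$ and \eqref{eq.count}, this proves the lemma.
\end{proof}

A skein $z$ in $\Sigma\times[0,1]$ acts on $\Sk_G(H)$ by gluing
$\Sigma\times\{1\}$ to $\partial H$, and on $\Sk_G(W)$ by gluing
$\Sigma\times\{0\}$ to $\partial W$. We write these actions as $y\mapsto zy$
and $x\mapsto xz$.

\begin{lemma}
\label{lem.dual}
{\rm (Dual families for $H$)}
For every $k\geq1$ there are an integer $S\geq\beta^tk^{td}$, skeins
$y_1,\dots,y_S$ in $H$, and skeins $z_1,\dots,z_S$ in $\Sigma\times[0,1]$ of
width at most $(bkc_j)$, such that
$$
z_l\,y_{l'}=\delta_{ll'}\,\emptyset \qquad\text{in }\Sk_G(H).
$$
\end{lemma}

\begin{proof}
Orient the edges of $\Gamma$, and frame it by $\Sigma$. Let
$\lambda=(\lambda_f)$ be a coloring of its $2t$ edges by elements of
$\Lambda_k$. At a vertex $o$, let $V_o(\lambda)$ be the tensor product of the
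four adjacent representations, dualized on incoming edges. A vector
$$
u\in\bigotimes_o\mathrm{Hom}(\BK,V_o(\lambda))
$$
defines a skein $y(\lambda,u)$ on $\Gamma$, which we push slightly into $H$.
Likewise, a vector $u'\in\bigotimes_o\mathrm{Hom}(V_o(\lambda),\BK)$ defines a
skein on $\Gamma$ with all orientations reversed. Place this second skein in
$\Sigma\times\{2/3\}$, add the circles $m_f\times\{1/3\}$ colored by
$\omega_k$, and call the result $z(\lambda,u')$. By Lemma \ref{lem.colors}, it
has width at most $(bkc_j)$.

We compute $z(\lambda',u')\,y(\lambda,u)$. The circle $m_f\times\{1/3\}$ bounds
a disc which is pierced by exactly two strands, of colors $\lambda_f$ and
$\lambda'_f$ and of opposite orientations. By \eqref{eq.encircle} and Lemma
\ref{lem.colors}(c), the circle acts on $V_{\lambda_f}\otimes
V_{\lambda'_f}^*$ as the projection onto the invariants. This projection is
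zero unless $\lambda_f=\lambda'_f$. In that case it is a cap followed by a cup,
divided by $\dim_qV_{\lambda_f}$.

So the product vanishes unless $\lambda=\lambda'$, and then it falls apart into
$t$ closed graphs, lying in disjoint balls. The graph at $o$ has two coupons,
one above the other, joined by four strands. Each strand goes out along a
segment of $\Gamma$ at one level and returns at the other, so the four strands
can be made monotone in the collar direction. The graph therefore evaluates to
a composition
$$
\BK\longrightarrow V_o(\lambda)\longrightarrow V_o(\lambda)\longrightarrow\BK,
$$
in which the outer maps are the coupons and the middle map is the isomorphism
defined by a framed braid. By semisimplicity this is a nondegenerate pairing of
the two coupons. We conclude that
$$
z(\lambda',u')\,y(\lambda,u)=\delta_{\lambda\lambda'}\,
\langle u',u\rangle_\lambda\,\emptyset
$$
for a nondegenerate pairing $\langle\ ,\ \rangle_\lambda$. Choose dual bases
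for every $\lambda$. By Lemma \ref{lem.colors}, the total number of basis
vectors is at least $(k^r)^{2t}(\beta k^{2N-r})^t=\beta^tk^{td}$.
\end{proof}

\subsection{Some lemmas on lens spaces and connected sums}

The next two lemmas supply the lower bounds. For $\SL_2$, the first is
contained in \cite{HP}. The second is the easy half of the connected sum
formula; see \cite{GJS}.

\begin{lemma}
\label{lem.lens}
For $p\geq1$, the dimension of $\Sk_G(L(p,1))$ is at least the number of
dominant weights $\nu\in P$ with $2|\nu|+4|\rho|<p$. In particular, for large
$p$ it is at least a positive constant times $p^r$.
\end{lemma}

\begin{proof}
Present $L(p,1)$ by surgery on the unknot $U\subset S^3$ with framing $p$. By
general position, its skein module is the quotient of $\Sk_G(S^3-U)$ by the
differences $x-x'$, where $x'$ is obtained from the ribbon graph $x$ by sliding
a strand over $U$.

Let $\A$ be the span of the functions
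$$
g_\eta(\lambda)=q^{p(\lambda,\lambda+2\rho)+(\eta,\lambda)},\qquad\eta\in P,
$$
of $\lambda\in P$. Since $q$ is not a root of unity, these are linearly
independent on every translate of the dominant cone. The lattice $P$ acts on
$\A$ by shifts, and $g_\eta(\lambda-\xi)$ is a nonzero constant times
$g_{\eta-2p\xi}(\lambda)$. So $P$ permutes the lines $\BK g_\eta$ freely, and
functions $g_\eta$ whose indices are distinct modulo $2pP$ remain independent
in the space of coinvariants $\A_P$.

For a ribbon graph $x\subset S^3-U$, put
$$
J_x(\lambda)=\dim_qV_\lambda\cdot\langle x\cup U_\lambda\rangle,
$$
where $U_\lambda$ is $U$ colored by $V_\lambda$, and the bracket is the
Reshetikhin--Turaev invariant. We claim that $J_x$ agrees with an element of
$\A$ for all sufficiently dominant $\lambda$, and that its class in $\A_P$ is
unchanged by slides.

Consider a slide of a strand of color $V$ along a band. (To treat $J_x$ alone,
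add a small circle of trivial color.) Shrink the band, so that this strand runs
next to $U$. Replacing $V$ by its dual if necessary, we may assume that they
run in the same direction. Cut both open. We obtain a tangle whose closure is
$x\cup U$, and we may straighten its $U$-strand, because $U$ is unknotted. The
tangle defines an endomorphism $q^{p(\lambda,\lambda+2\rho)}T_\lambda$ of
$V_\lambda\otimes V$, where the scalar accounts for the framing of $U$.

Every crossing of the straight strand is with a strand of fixed color. The
corresponding $R$-matrix has entries which are fixed polynomials in the
generators $E_i,F_i$ and $K_\eta$ ($\eta\in P$) of the quantum group, acting on
$V_\lambda$. The same is therefore true of $T_\lambda$.

For sufficiently dominant $\lambda$, the multiplicity of $V_{\lambda+\xi}$ in
$V_\lambda\otimes V$ is that of the weight $\xi$ in $V$. The sum of the
multiplicity spaces is the quotient of $V_\lambda\otimes V$ by the images of
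the $F_i$. With the coproduct of \cite{Ja}, this quotient satisfies
$$
[F_iu\otimes w]=-[u\otimes F_iK_{\alpha_i}w].
$$
So if $u_\lambda$ is a highest weight vector, the map
$w\mapsto[u_\lambda\otimes w]$ from $V$ to the quotient is onto, and by
dimension it is an isomorphism. The same rule and the triangular decomposition
show that $T_\lambda$ acts on the quotient by a matrix whose entries are fixed
linear combinations of the functions $q^{(\eta,\lambda)}$. In particular, this
is true of its trace $\tau_\xi(\lambda)$ on the multiplicity space of
$V_{\lambda+\xi}$. By \eqref{eq.qdim}, the function
$$
f_\xi(\lambda)=q^{p(\lambda,\lambda+2\rho)}\,\dim_qV_\lambda\,
\dim_qV_{\lambda+\xi}\,\tau_\xi(\lambda)
$$
lies in $\A$. Now we have
$$
J_x(\lambda)=\sum_\xi f_\xi(\lambda),\qquad
J_{x'}(\lambda)=\sum_\xi f_\xi(\lambda-\xi),
$$
where $\xi$ runs over the distinct weights of $V$. The first equality computes
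the quantum trace of our tangle. The second is the usual calculation behind the
sliding property of the Kirby color \cite[Sec.~3.1]{BK}. Namely, fuse
$U_\lambda$ with the parallel strand of $x'$ into strands of color
$V_{\lambda-\xi}$. The short arc of color $V_\lambda$ that remains at the band
gives $\dim_qV_{\lambda-\xi}/\dim_qV_\lambda$ times the projection of
$V_{\lambda-\xi}\otimes V$ onto its $V_\lambda$-isotypic part. This proves the
claim, and so $J$ defines a linear map $\Sk_G(L(p,1))\to\A_P$.

Let $x_\nu$ be a meridian of $U$ colored by $V_\nu$, and let $\chi_\nu$ be the
character of $V_\nu$. In the notation of \eqref{eq.encircle},
$$
J_{x_\nu}(\lambda)=q^{p(\lambda,\lambda+2\rho)}(\dim_qV_\lambda)^2\,
\chi_\nu(\lambda).
$$
These elements of $\A$ are linearly independent, since $\BK[P]$ is an integral
domain. Moreover, $J_{x_\nu}$ involves only functions $g_\eta$ with
$|\eta|\leq2|\nu|+4|\rho|$. Distinct weights of size less than $p$ are distinct
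modulo $2pP$, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem.sum}
There is a surjection $\Sk_G(M_1\#M_2)\to\Sk_G(M_1)\otimes\Sk_G(M_2)$.
\end{lemma}

\begin{proof}
Cut a ribbon graph along the separating sphere, and attach a ball to each half.
The spaces of skeins in these two balls, with the given colored endpoints, are
dual to each other under gluing, by semisimplicity. Fill the balls with dual
bases and sum. This operation commutes with moving a piece of graph in
$S^2\times[0,1]$ from one side of the sphere to the other. Hence it respects
isotopy, and it respects the local relations, which may be applied away from
the sphere. It sends a disjoint union $x_1\cup x_2$ to $x_1\otimes x_2$.
\end{proof}

\subsection{Proof of Theorems \ref{thm.1} and \ref{thm.2}}

Let $x_1,\dots,x_m$ be ribbon graphs which are linearly independent in
$\Sk_G(M)$, where $M=X(\mu_1,\dots,\mu_s)$. Since $H$ is a neighborhood of a
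graph, we may assume that they lie in $W$. Choose $n_0$ so that all of them
have width at most $n_0$ at every disc.

Fix $k$, and take $y_l$ and $z_l$ from Lemma \ref{lem.dual}. We claim that the
$mS$ skeins $x_hz_l$ are linearly independent in $\Sk_G(W)$. Suppose that
$\sum_{h,l}a_{hl}\,x_hz_l=0$. Glue in $H$, carrying the skein $y_{l'}$. In
$\Sk_G(M)$ we get
$$
0=\sum_{h,l}a_{hl}\,x_h\cup(z_l\,y_{l'})=\sum_ha_{hl'}\,x_h .
$$
So all the coefficients vanish, as claimed.

The skeins $x_hz_l$ lie in $\F(bkc_j+n_0)$. Lemma \ref{lem.count}, with $n=bk$,
gives
$$
m\,\beta^tk^{td}\leq(1+o(1))\,a^{7t}(9bk)^{td}\prod_{i=1}^s(5\|\mu_i\|)^r .
$$
The powers of $k$ on the two sides agree. Letting $k\to\infty$, we obtain a
bound on $m$ in which $n_0$ no longer appears. Since ribbon graphs span
$\Sk_G(M)$, this proves \eqref{eq.main} with
$$
C_G=a^7(9b)^d/\beta.
$$
For $\SL_2$ we have $a=\beta=1$, $b=4$ and $d=3$, so $C_G=36^3$. The case $s=0$
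is Theorem \ref{thm.1}(a).

Next, let $X$ be a solid torus with a fixed triangulation. The slope that
yields $L(p,1)$ has length $O(p)$. So Lemma \ref{lem.lens} shows that the
exponent $r$ in \eqref{eq.main} cannot be lowered.

Finally, by Lemma \ref{lem.lens} we may fix $p$, depending only on $G$, with
$\dim\Sk_G(L(p,1))\geq2$. Choose a simplicial triangulation of $L(p,1)$ with
$t_0$ tetrahedra, two of which are disjoint. The connected sum of $n$ copies
has a triangulation with at most $nt_0$ tetrahedra, and by Lemma \ref{lem.sum}
its skein module has dimension at least $2^n$. This proves Theorem
\ref{thm.1}(b), with $c_G=2^{1/(2t_0)}$.
\qed

\subsection{Proof of Theorem \ref{thm.3}}

We use the following theorem of Bowditch \cite{Bo}. Consider compact Riemannian
$3$-manifolds with boundary, of uniformly bounded geometry. This means that the
sectional curvature and the second fundamental form of the boundary are
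bounded, while the injectivity radii of the manifold (away from its boundary)
and of the boundary, and the width of a collar, are bounded below. Then these
manifolds have triangulations which are uniformly bilipschitz, when every
simplex is given the regular Euclidean metric with unit edges. Below,
$\kappa_1$ and $\kappa_2$ denote universal constants.

Fix a Margulis constant. The radius of the Margulis tube around a closed
geodesic tends to infinity as its length tends to zero \cite{Me}. Choose
$\epsilon$, smaller than the Margulis constant, so that this radius is at least
$3$ for all geodesics shorter than $\epsilon$. Let $\gamma_1,\dots,\gamma_s$ be
these geodesics in $M$, and write the radii of their Margulis tubes as $R_i+1$.
Let $X$ be the complement of the open tubes of radii $R_i$.

The manifold $X$ has uniformly bounded geometry. Indeed, its boundary tori are
flat, have principal curvatures $\tanh R_i$ and $\coth R_i$, and have disjoint
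collars of width $1$. Outside the chosen Margulis tubes, the injectivity radius
of $M$ is at least $\epsilon/2$. An isometry of complex length $\ell+i\theta$
moves a point at distance $u$ from its axis by the distance $\delta$ given by
$$
\sinh^2(\delta/2)=\sinh^2(\ell/2)\cosh^2u+\sin^2(\theta/2)\sinh^2u .
$$
This expression changes by a bounded factor for $R_i-1\leq u\leq R_i+1$. So the
injectivity radius of $M$ is bounded below on all of $X$. An essential loop in
$\partial X$ is either essential in $M$ or a multiple of a meridian, so its
length is bounded below as well.

It follows that $X$ has a uniformly bilipschitz triangulation. Its vertices
have bounded degree. Coning off the boundary tori, we obtain a triangulation in
our sense, with
$$
t\leq\kappa_1\vol(M).
$$

The meridian $\mu_i$ of the $i$th tube has Euclidean length $2\pi\sinh R_i$.
Hence it is homotopic to a path of $O(\sinh R_i)$ edges. Pushing this path off
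the vertices, we get a curve with $O(\sinh R_i)$ crossings with the edges.
Resolve its self-intersections according to its orientation. The essential
components of the result are parallel and their total homology class is
primitive, so one of them represents $\mu_i$. The tube has volume
$v_i=\pi\ell(\gamma_i)\sinh^2R_i$, and therefore
$$
\|\mu_i\|\leq\kappa_2\sqrt{v_i/\ell(\gamma_i)} .
$$
Now apply Theorem \ref{thm.2} to $M=X(\mu_1,\dots,\mu_s)$. Since $s\leq4t$ and
$\prod_i\sqrt{v_i}\leq e^{\vol(M)}$, every factor other than
$\prod_i\ell(\gamma_i)^{-r/2}$ is at most exponential in $\vol(M)$.
\qed

\section{Some remarks on the bounds}

For $\SL_2$, the dimension of the skein module at generic $q$ is at least the
number of isolated noncentral points of the character scheme, counted with
multiplicity \cite{D}. A triangulation describes flat connections by $O(t)$
equations of bounded degree, so B\'ezout's theorem suggests that the number of
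such points should be at most exponential in $t$. Theorem \ref{thm.1}(a) may be
viewed as a quantum form of this estimate, which requires no hypothesis on the
character scheme.

Triangulations lift to covers. So if $M'\to M$ is a cover of degree $n$, then
$\log\dim\Sk_G(M')$ is at most $n$ times a constant depending only on $M$ and
$G$. Similarly, Theorem \ref{thm.3} bounds the dimension by $(C'_G)^{\vol(M)}$
for every hyperbolic manifold without geodesics shorter than $\epsilon$.

The product over short geodesics in Theorem \ref{thm.3} cannot be omitted, and
for $\SL_2$ its exponent is optimal. The $1/n$ surgeries on the figure-eight
knot have bounded volume, and their core geodesics have length of order
$n^{-2}$ \cite{NZ}. The dimensions of their generic Kauffman bracket skein
modules grow linearly in $n$ \cite{DKS}.

We have not determined the best base of the exponential in Theorem \ref{thm.1},
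and we expect that $36^3$ is far from it.

\begin{thebibliography}{[PRV]}

\bibitem[Ba]{Ba} C.-Y. Bai,
{\em Derived skein module},
preprint 2026, {\tt arXiv:2606.11122}.

\bibitem[BK]{BK} B. Bakalov and A. Kirillov, Jr.,
{\em Lectures on tensor categories and modular functors},
University Lecture Series {\bf 21}, Amer. Math. Soc. (2001).

\bibitem[B]{B} G. Belletti,
{\em Dimension bounds on skein modules},
preprint 2026, {\tt arXiv:2611.40393}.

\bibitem[BD]{BD} G. Belletti and R. Detcherry,
{\em An effective proof of finiteness for Kauffman bracket skein modules},
preprint 2025, {\tt arXiv:2507.02589}.

\bibitem[Bo]{Bo} B. H. Bowditch,
{\em Bilipschitz triangulations of riemannian manifolds},
preprint, University of Warwick.

\bibitem[Co]{Co} S. C. Coutinho,
{\em A primer of algebraic $D$-modules},
London Math. Soc. Student Texts {\bf 33}, Cambridge University Press (1995).

\bibitem[D]{D} R. Detcherry,
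{\em Lower bounds for the dimension of Kauffman bracket skein modules by
reduction modulo primes},
preprint 2026, {\tt arXiv:2612.22281}.

\bibitem[DKS]{DKS} R. Detcherry, E. Kalfagianni and A. S. Sikora,
{\em Kauffman bracket skein modules of small $3$-manifolds},
{\tt arXiv:2305.16188}.

\bibitem[GJS]{GJS} S. Gunningham, D. Jordan and P. Safronov,
{\em The finiteness conjecture for skein modules},
Invent. Math. {\bf 232} (2023) 301--363; revised version,
{\tt arXiv:1908.05233}.

\bibitem[HP]{HP} J. Hoste and J. H. Przytycki,
{\em The $(2,\infty)$-skein module of lens spaces; a generalization of the
Jones polynomial},
J. Knot Theory Ramifications {\bf 2} (1993) 321--333.

\bibitem[Ja]{Ja} J. C. Jantzen,
{\em Lectures on quantum groups},
Graduate Studies in Mathematics {\bf 6}, Amer. Math. Soc. (1996).

\bibitem[JR]{JR} D. Jordan and I. Romaidis,
{\em Finiteness and holonomicity of skein modules},
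preprint 2025, {\tt arXiv:2509.22313}.

\bibitem[K]{K} E. Kitaeff,
{\em Dimension of the skein module of a Dehn filling},
preprint 2025, {\tt arXiv:2512.05570}.

\bibitem[Li]{Li} W. B. R. Lickorish,
{\em The skein method for three-manifold invariants},
J. Knot Theory Ramifications {\bf 2} (1993) 171--194.

\bibitem[Me]{Me} R. Meyerhoff,
{\em A lower bound for the volume of hyperbolic $3$-manifolds},
Canad. J. Math. {\bf 39} (1987) 1038--1056.

\bibitem[NZ]{NZ} W. D. Neumann and D. Zagier,
{\em Volumes of hyperbolic three-manifolds},
Topology {\bf 24} (1985) 307--332.

\bibitem[PRV]{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan,
{\em Representations of complex semi-simple Lie groups and Lie algebras},
Ann. of Math. {\bf 85} (1967) 383--429.

\bibitem[Tu]{Tu} V. G. Turaev,
{\em Quantum invariants of knots and $3$-manifolds},
de Gruyter Studies in Mathematics {\bf 18} (1994).

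\end{thebibliography}
\end{document}
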